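\documentclass[11pt,leqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{mathtools,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\en}{\epsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\KC}{K_{\C}^{-1}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Critical Ising correlations on a Riemann surface]{Energy and spin correlations in the critical Ising model on a Riemann surface}
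\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the scaling limit of all multi-point energy, spin and mixed correlations in the critical Ising model on a compact Riemann surface of any genus. The limits are explicit in terms of theta functions and the prime form. The surface may be approximated by arbitrary isoradial graphs with bounded angles. Near finitely many points, such as conical singularities, both the graph and its ferromagnetic couplings are unrestricted. Neither the surface nor the marked points are assumed to be generic. We also prove that ratios of Kac--Ward determinants converge to ratios of squared moduli of theta constants.

The correlations split into $2^{2g}$ sectors, which may have many zero modes. We twist the Kac--Ward operator by complex characters and reach the degenerate sectors by the maximum principle. This determines the square of each contribution, and a deformation argument then shows that all the signs are positive.
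\end{abstract}

\maketitle

\section{Introduction}

The two-dimensional Ising model is the basic example of a lattice model whose critical behavior should be described by a conformal field theory. On a closed surface of genus $g$, both sides of this correspondence involve a sum over the $2^{2g}$ spin structures. On the lattice, the terms are square roots of Kac--Ward determinants \cite{Cim10,Cim12,CCK}. In the continuum, they are expressed through theta functions by bosonization \cite{AMV,DFSZ,DVV}. Costa-Santos and McCoy \cite{CM} compared the two numerically in genus two.

In planar domains the correspondence is now a theorem. Smirnov's fermionic observables \cite{Smi} led to the scaling limits of energy correlations \cite{HS,Hon}, spin correlations \cite{CHI15} and mixed correlations \cite{CHI21}. The methods were extended to isoradial graphs in \cite{CS12,CIM}.

On a torus, the energy density goes back to Ferdinand and Fisher \cite{FF}. Izyurov, Kemppainen and Tuisku \cite{IKT} computed all energy correlations on the square lattice and proposed the extension to Riemann surfaces. Bayraktaroglu and Izyurov \cite{BI} then treated spin correlations in the same setting, leaving higher genus open. These papers name three obstacles. A flat metric must have conical singularities. The relative weights of the spin structures can no longer be found by Fourier analysis. Finally, the fermions have zero modes, whose number depends on the surface and on the positions of the spins. For the dimer model, Basok \cite{Bas} dealt with the first two problems by extending the method of Dub\'edat \cite{Dub}, and obtained the ratios of signed partition functions on generic marked surfaces.

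In this paper we compute the energy and spin correlations on every compact Riemann surface. At the singular points we use only the maximum principle for the primitive of the square of a discrete fermion. It holds for any ferromagnetic weights, as in Chelkak's work \cite{Che}, so no analysis of a lattice cone is needed. To compare the spin structures, we follow Dub\'edat and differentiate a determinant along a family of flat connections.

The main new point is the treatment of the zero modes. The square of the contribution of a spin structure is a value of an entire function of a \emph{complex} connection. These functions converge off a hypersurface, hence everywhere. The sign lost in this way is recovered by deforming the model and the observables until the Pfaffian is visibly non-negative, while its square stays away from zero. The positivity rests on a contraction property of the Kac--Ward matrix found by Lis \cite{Lis2}. No exact solution on a torus is used. The dependence on the positions of the spins is then found by the local arguments of \cite{CHI15,CIM}.

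\section{Main results}

\subsection{Setup and notation}

Let $\Sigma$ be a compact Riemann surface of genus $g\ge0$, let $\cP\subset\Sigma$ be finite, and fix a flat conformal metric on $\Sigma\setminus\cP$. Let $G=G^\delta$ be finite graphs without loops embedded in $\Sigma$. We assume that the faces are discs and that the edges are smooth and leave each vertex in distinct directions. Given weights $x_e\in(0,1)$, we consider the Ising model on the \emph{faces} of $G$: the probability of a spin configuration $\sigma$ is proportional to the product of $x_e$ over the edges separating opposite spins.

Mark a point in each face and join it to the vertices of that face. The new segments are called \emph{corners}. They cut $\Sigma$ into quadrilaterals, one for each edge of $G$.

\begin{defn}
The weighted graphs $G^\delta$, $\delta\to0$, form an \emph{isoradial approximation} of $\Sigma$ if the following holds for some $\alpha_0>0$. Every point of $\Sigma\setminus\cP$ has a neighborhood $D$ with an isometric holomorphic coordinate $z$, and for small $\delta$ there are embeddings $z_\delta:D\to\C$, converging to $z$ in $C^1$, such that:
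\begin{enumerate}
\item $z_\delta$ maps the quadrangulation in $D$ onto a part of a tiling of the plane by rhombi with side $\delta$ and angles at least $2\alpha_0$, the edges of $G$ becoming diagonals;
\item the edges meeting $D$ have critical weights $x_e=\tan(\alpha_e/2)$, where $2\alpha_e$ is the angle of the rhombus at the endpoints of $e$.
\end{enumerate}
\end{defn}

Thus nothing is required in shrinking neighborhoods of $\cP$. Examples include subdivisions of any surface glued from rhombi, with any cone angles, cf.\ \cite{Mer}, and the tori of \cite{IKT,BI}. Every surface of positive genus can even be approximated by squares. Indeed, let $\cP$ be the zero set of an Abelian differential, and perturb this differential by $O(\delta)$ away from $\cP$ to a closed form whose periods relative to $\cP$ lie in $\sqrt2\delta(\Z+\ii\Z)$. Then pull back the square grid by its primitive.

For an edge $e$ as in the definition, separating faces $f$ and $f'$, put
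\[
\en_e=\sigma_f\sigma_{f'}-\bar\en_e,\qquad \bar\en_e=\frac{\pi-2\alpha_e}{\pi\cos\alpha_e},\qquad \ell_e=2\delta\sin\alpha_e.
\]
Thus $\ell_e$ is the distance between the two spins, and $\bar\en_e=1/\sqrt2$ on the square lattice.

Fix a canonical homology basis $\mathcal A_j,\mathcal B_j$, with normalized Abelian differentials $\omega=(\omega_1,\dots,\omega_g)$ and period matrix $\tau$. For $\chi=(a,b)\in\C^g\times\C^g$ and $d\in\C^g$, let
\[
\theta_\chi(d)=\sum_{m\in\Z^g}\exp\big(\pi\ii(m+a)\cdot\tau(m+a)+2\pi\ii(m+a)\cdot(d+b)\big).
\]
The letter $\nu$ always denotes a characteristic in $\{0,\frac12\}^{2g}$. If $g=0$, there is one such $\nu$, and $\theta=1$. Points of $\Sigma$ are lifted to the universal cover, and in arguments of $\theta$ they stand for their Abel images. We denote by $E(z,w)=(z-w)(1+O((z-w)^2))$ the prime form \cite{Fay}, and put $B(z,w)=\partial_z\partial_w\log E(z,w)$. Away from $\cP$, differentials are identified with their coefficients in isometric coordinates.

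Let $u_1,\dots,u_n,z_1,\dots,z_k$ be distinct points of $\Sigma\setminus\cP$, with $n$ even. For $s\in\{\pm1\}^n$, put
\[
d_s=\frac12\sum_is_iu_i,\qquad N_s=\prod_{i<l}|E(u_i,u_l)|^{s_is_l/2},\qquad \Pi_s(z)=\prod_iE(z,u_i)^{s_i/2},
\]
and
\begin{equation}\label{eq:W}
W_{\chi,s}(z_1,\dots,z_k)=\sum_{M}\prod_{\{j,l\}\in M}B(z_j,z_l)\Big[\prod_{j\text{ unmatched}}\big(\omega(z_j)\cdot\nabla+\partial\log\Pi_s(z_j)\big)\theta_\chi\Big](d_s).
\end{equation}
Here $M$ runs over all partial matchings of $\{1,\dots,k\}$, and $\nabla$ acts on the argument of $\theta_\chi$. Finally, let
\begin{equation}\label{eq:cW}
\cW_\chi=\sum_{s:\,\sum s_i=0}N_s\,W_{\chi,s}\,\ov{W_{\bar\chi,s}},\qquad
\Theta_\chi=\sum_{s:\,\sum s_i=0}N_s\,\theta_\chi(d_s)\,\ov{\theta_{\bar\chi}(d_s)}.
\end{equation}
Both are entire in $\chi$ and non-negative for real $\chi$, and $\cW_\chi=\Theta_\chi$ if $k=0$. For $n=0$ we have $d_s=0$ and $N_s=\Pi_s=1$, and we write $W_\chi$ for \eqref{eq:W}.

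\subsection{Main results}

Throughout, $G^\delta$ is an isoradial approximation of $\Sigma$, the edges $e_j$ converge to $z_j$, and the faces $u_i^\delta$ converge to $u_i$. We begin with the energy correlations.

\begin{thm}\label{thm:energy}
For every $g\ge0$ and $k\ge1$, as $\delta\to0$,
\[
\E\Big[\prod_{j=1}^k\frac{\pi\en_{e_j}}{\ell_{e_j}}\Big]\longrightarrow\frac{\sum_\nu|W_\nu(z_1,\dots,z_k)|}{\sum_\nu|\theta_\nu(0)|}.
\]
\end{thm}

Only characteristics of the same parity as $k$ contribute. For example,
\[
W_\nu(z)=\omega(z)\cdot\nabla\theta_\nu(0),\qquad W_\nu(z,w)=\theta_\nu(0)B(z,w)+\sum_{j,l}\omega_j(z)\omega_l(w)\partial_j\partial_l\theta_\nu(0).
\]
On a hyperelliptic surface of genus three, the even characteristic with $\theta_\nu(0)=0$ is absent from the denominator but does enter the two-point function.

For the square lattice on a torus, the convergence is \cite[Theorem 5]{IKT}, where the limit has different Pfaffian forms for even and odd $k$. For $k=3$ and odd $\nu$, we get $W_\nu(z_1,z_2,z_3)=W_\nu(z_1)\sum_{j<l}\wp(z_j-z_l)$. This matches their expression, since the sum of $\wp$-functions is the square of $\zeta(z_1-z_2)+\zeta(z_2-z_3)+\zeta(z_3-z_1)$.

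The next theorem adds the spins. Correlations with an odd number of spins vanish by symmetry.

\begin{thm}\label{thm:mixed}
For every $g\ge0$, even $n\ge0$ and $k\ge0$, as $\delta\to0$,
\[
\delta^{-n/8}\,\E\Big[\prod_{i=1}^n\sigma_{u_i^\delta}\prod_{j=1}^k\frac{\pi\en_{e_j}}{\ell_{e_j}}\Big]\longrightarrow C_\sigma^n\,2^{-n/4}\,\frac{\sum_\nu\cW_\nu^{1/2}}{\sum_\nu|\theta_\nu(0)|},
\]
where $C_\sigma=2^{1/6}e^{\frac32\zeta'(-1)}$, with $\zeta$ now the Riemann zeta function.
\end{thm}

For the square lattice on a torus, the convergence is due to \cite{BI}, confirming predictions of \cite{DFSZ}. The constant $C_\sigma$ is taken from the full-plane result of \cite{CIM}. Our proofs give no rate of convergence.

We also obtain the weights of the sectors. Let $q_\nu$ be the quadratic form on $H_1(\Sigma,\Z_2)$ of the spin structure with characteristic $\nu$. Let $Z_\nu=\sum_\xi(-1)^{q_\nu(\xi)}\prod_{e\in\xi}x_e$, the sum being over the even subgraphs of $G$. Then $Z_\nu^2$ is the corresponding Kac--Ward determinant.

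\begin{thm}\label{thm:sectors}
For every $\nu$, as $\delta\to0$,
\[
\frac{Z_\nu}{\sum_{\nu'}Z_{\nu'}}\longrightarrow\frac{|\theta_\nu(0)|}{\sum_{\nu'}|\theta_{\nu'}(0)|}.
\]
\end{thm}

This is the relation between determinants and theta constants observed numerically in \cite{CM}; see also the discussion of $\bar\partial$-torsions in \cite{Cim12}.

\section{Partition functions and Kac--Ward determinants}

A \emph{spin structure} is a double cover of the bundle of tangent directions which is connected over every point. In a chart, a lifted direction is an angle $\phi$ modulo $4\pi$. Pair up the faces $u_i^\delta$ by dual paths, and let $\gamma_0$ be their sum modulo two. Exchanging the sheets of a spin structure $L'$ across $\gamma_0$ gives a \emph{ramified spin structure} $L$. We put $q_L(\xi)=q_{L'}(\xi)+|\xi\cap\gamma_0|$ and
\[
Z_L[e_1,\dots,e_k]=\sum_\xi(-1)^{q_L(\xi)}\prod_{e\in\xi}x_e\prod_{j=1}^k\frac{\pi}{\ell_{e_j}}\big(1-2\cdot\mathbf 1_{e_j\in\xi}-\bar\en_{e_j}\big),
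\]
writing $Z_L$ when $k=0$. The sum of $(-1)^{q_{L'}(\xi)}$ over $L'$ is $2^{2g}$ if $\xi$ is null-homologous modulo two, and $0$ otherwise. Null-homologous $\xi$ are exactly the domain walls of spin configurations. Therefore
\begin{equation}\label{eq:sectors}
\E\Big[\prod_i\sigma_{u_i^\delta}\prod_j\frac{\pi\en_{e_j}}{\ell_{e_j}}\Big]=\frac{\sum_LZ_L[e_1,\dots,e_k]}{\sum_{L'}Z_{L'}}.
\end{equation}

We regard a half-edge $h$ as a tangent direction at its vertex, lifted to $L$. We consider functions $\psi$ taking opposite values on the two lifts, with the bilinear product $\langle\psi,\psi'\rangle=\sum\psi(h)\psi'(h)$, where each half-edge is counted once. At a vertex of degree $d$, list the lifted half-edges counterclockwise as $h_j$, $j\in\Z/2d\Z$, so that $\psi(h_{j+d})=-\psi(h_j)$. Let $h^*$ be obtained by sliding $h$ to the other end of its edge and turning it counterclockwise by $\pi$. With $y_e=x_e^{-1}$, define
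\[
(J\psi)(h)=\psi(h^*),\qquad (A\psi)(h_j)=\sum_{l=j+1}^{j+d-1}\psi(h_l),\qquad K=yJ-A.
\]
These operators are real and antisymmetric, and $J^2=-\mathrm{Id}$.

The operator $xJ^{-1}A$ sums over the non-backtracking continuations of an oriented edge. It is the Kac--Ward transition matrix: the usual half-winding phases appear on factoring $e^{\ii\phi_h/2}$ out of $\psi(h)$. Cimasoni's theorem \cite{Cim10}, see also \cite[Section 4]{CCK}, states that $\det(\mathrm{Id}-xJ^{-1}A)=Z_L^2$. This is a polynomial identity, so it includes the ramified case by changing the signs of the weights on $\gamma_0$. Choosing the orientation so that $\Pf J=1$, we get
\begin{equation}\label{eq:KW}
\Pf K=\sum_\xi(-1)^{q_L(\xi)}\prod_{e\notin\xi}y_e.
\end{equation}

Denote by $h^-$ and $h^+$ the lifted corners to the right and to the left of $h$. The formula
\begin{equation}\label{eq:X}
X(h^\mp)=(A\psi)(h)\pm\psi(h)
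\end{equation}
defines a function on corners, since both $X(h_j^+)$ and $X(h_{j+1}^-)$ equal $\sum_{l=j+1}^{j+d}\psi(h_l)$. It changes sign around each vertex. The map $\psi\mapsto X$ is a bijection onto such functions, and we use $\psi$ and $X$ interchangeably. Such changes of variables are discussed in \cite{Lis1,CCK}.

For every edge, including those near $\cP$, put $\alpha_e=2\arctan x_e$. The next lemma is a version of the contraction estimate of \cite{Lis2}.

\begin{lem}\label{lem:accretive}
Suppose that
\begin{equation}\label{eq:angle}
\textstyle\sum_{e\ni v}\alpha_e\le\pi\quad\text{for every vertex }v.
\end{equation}
Then $\langle J\psi,K\psi\rangle\ge0$ for all real $\psi$.
\end{lem}

\begin{proof}
Since $2(J\psi)(A\psi)\le y(J\psi)^2+x(A\psi)^2$ pointwise,
\[
2\langle J\psi,K\psi\rangle\ge\sum_h\big(y\,\psi(h)^2-x\,(A\psi)(h)^2\big).
\]
For each half-edge $h$, with $\alpha=\alpha_e$, consider
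\[
w(t)=(A\psi)(h)\frac{\cos(t/2)}{\cos(\alpha/2)}-\psi(h)\frac{\sin(t/2)}{\sin(\alpha/2)},\qquad|t|\le\alpha.
\]
Then $w(\pm\alpha)=X(h^\pm)$, and $\int(w'^2-\frac14w^2)=[ww']_{-\alpha}^{\alpha}=y\,\psi(h)^2-x\,(A\psi)(h)^2$. Around a vertex, these functions concatenate to a continuous antiperiodic function on an interval of length at most $2\pi$. Its frequencies are at least $\frac12$ in absolute value, so the total integral is non-negative.
\end{proof}

We will need energy insertions spread over many edges. Given real vectors $\beta_1,\dots,\beta_k$ and numbers $\eta_1,\dots,\eta_k$, let $U_j$ be the matrix with columns $\beta_j,J\beta_j$. Put $U=(U_1,\dots,U_k)$, $I=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, $R=\mathrm{diag}(\eta_jI^{-1})$, and
\[
\cQ(\beta,\eta)=\prod_j(\partial_{t_j}-\eta_j)\,\Pf\Big(K+\sum_jt_jU_jIU_j^{\top}\Big)\Big|_{t=0}.
\]
For an isoradial edge, put $\kappa_e=\frac12x_e(1+\bar\en_e)$.

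\begin{lem}\label{lem:Q}
\textup{(i)} $\cQ(\beta,\eta)^2=\det\left(\begin{smallmatrix}K&U\\U^{\top}&R\end{smallmatrix}\right)$.

\textup{(ii)} If $\beta_j$ is supported on $e_j$, $|\beta_j|^2=2\pi y_{e_j}/\ell_{e_j}$ and $\eta_j=\kappa_{e_j}|\beta_j|^2$, then $Z_L[e_1,\dots,e_k]=\cQ(\beta,\eta)\prod_ex_e$.

\textup{(iii)} If \eqref{eq:angle} holds, then $\cQ(\beta,0)\ge0$ for all $\beta$.
\end{lem}

\begin{proof}
Let $p(t)$ be the Pfaffian in the definition. It is affine in each $t_j$, because $U_jIU_j^\top$ has rank at most two. For non-zero $\eta_j$ we thus have $\cQ=p(-1/\eta_1,\dots,-1/\eta_k)\prod(-\eta_j)$. Hence $\cQ^2=\det R\cdot\det(K-UR^{-1}U^\top)$, and (i) follows by Schur's formula and continuity.

In (ii), $U_jIU_j^\top$ is $|\beta_j|^2$ times the block of $J$ on $e_j$. In \eqref{eq:KW}, the operator $2y_e(\partial_{y_e}-\kappa_e)$ inserts the factor $2\cdot\mathbf 1_{e\notin\xi}-1-\bar\en_e$, as required.

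For (iii), note that $\langle J\psi,U_jIU_j^\top\psi\rangle=\langle\psi,\beta_j\rangle^2+\langle\psi,J\beta_j\rangle^2$. By Lemma \ref{lem:accretive}, the matrix $K+\sum t_jU_jIU_j^\top+t_0J$ is invertible when all $t_j\ge0$ and $t_0>0$. Its Pfaffian is positive for large $t_0$, hence for all $t_0>0$. So $p\ge0$ on the positive orthant, and its coefficient of $t_1\cdots t_k$ is non-negative.
\end{proof}

Finally, fix a reference ramified spin structure $L_0$, to be specified in Section \ref{sec:limits}. For $\chi=(a,b)\in\C^{2g}$, let $L_\chi$ be $L_0$ twisted by the multipliers $e^{2\pi\ii a_j}$ along $\mathcal A_j$ and $e^{-2\pi\ii b_j}$ along $\mathcal B_j$. Let $K_\chi$ be the operator $K$ acting on functions with these multipliers. After choosing a lift of each vertex to the universal cover, it is a matrix whose entries are entire in $\chi$. Over any fixed disjoint discs, the lifts can be chosen so that it does not depend on $\chi$. The $L_\nu$ are the $2^{2g}$ ramified spin structures.

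\section{Discrete holomorphic fermionic observables on a surface}

We call $\psi$, or $X$, a \emph{solution} on an edge $e$ if $K\psi$ vanishes on both halves of $e$. By \eqref{eq:X}, these are two independent linear relations between the values of $X$ on the four sides of the quadrilateral of $e$. The following lemma holds for all weights in $(0,1)$; cf.\ \cite{Smi} and \cite[Section 2]{Che}.

\begin{lem}\label{lem:H}
Let $X$ be a real solution in a disc $D$ made of quadrilaterals, possibly containing some $u_i^\delta$. There is a function $H$ on the vertices and faces of $G$ in $D$ such that $H(v)-H(f)=X(c)^2$ for every corner $c=(vf)$. It attains its maximum on $\partial D$. If $X$ vanishes on all quadrilaterals touching $\partial D$, then $X=0$ in $D$.
\end{lem}

\begin{proof}
Let $h$ be the half at $v$ of an edge $(vv')$, and put $p=\psi(h)$, $q=\psi(h^*)$. Then $X(h^\mp)=yq\pm p$ and $X(h^{*\mp})=-yp\pm q$. Going from $v$ to $v'$ through either adjacent face gives
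\[
H(v)-H(v')=(y^2-1)(q^2-p^2),
\]
so $H$ is well defined.

Suppose that $v$ is an inner vertex with $H(v)\ge H(v')$ for all its neighbors. For each $h$ at $v$ we then have $X(h^-)X(h^+)=y^2q^2-p^2\ge0$, with equality only if $p=q=0$. As $X$ changes sign around $v$, equality holds for some $h$. Then $X(h^\pm)=0$, so equality holds for the adjacent half-edges, and so on. Thus $X=0$ around $v$, and $H(v')=H(v)$ for all neighbors. Since $H(f)\le H(v)$ for every corner and $G$ is connected, both claims follow.
\end{proof}

In an isoradial chart, we identify edges and corners with their midpoints. Let $\phi_h$ be the direction of $h$, and let $\phi_c=\phi_h\pm\alpha_e$ be that of $c=h^\pm$. Put $\lambda_e=\sin(\alpha_e/2)$. Let $\rho_e^\pm(h)=e^{\mp\ii\phi_h/2}$ on the halves of $e$, and $\rho_e^\pm=0$ elsewhere. We have
\[
J\rho_e^\pm=\mp\ii\rho_e^\pm,\qquad\langle\rho_e^+,\rho_e^-\rangle=2,\qquad\langle\rho_e^\pm,\rho_e^\pm\rangle=0.
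\]
Suppose that on the four sides of the rhombus of $e$,
\begin{equation}\label{eq:shol}
X(c)=F^+e^{\ii\phi_c/2}+F^-e^{-\ii\phi_c/2}.
\end{equation}
Then \eqref{eq:X} gives, on $e$,
\begin{equation}\label{eq:psiF}
\psi=-\ii\lambda_e(F^+\rho_e^--F^-\rho_e^+),\qquad A\psi=\cos(\alpha_e/2)(F^+\rho_e^-+F^-\rho_e^+),
\end{equation}
so $K\psi=0$ there. By dimension, every solution on $e$ has this form. For a real solution, $F^-=\ov{F^+}$, and $e\mapsto F^+$ is s-holomorphic in the sense of \cite{CS12}, up to a constant phase. For the faces $f,f'$ adjacent to $e$,
\begin{equation}\label{eq:dH}
\delta\big(H(f')-H(f)\big)=-2\re\big[(F^+)^2(f'-f)\big].
\end{equation}

We use two results of Chelkak and Smirnov \cite[Proposition 3.11 and Theorem 3.12]{CS12} about real solutions in an isoradial disc. First, if $H$, with some choice of the additive constant, has constant sign in the disc, then in the concentric disc of half the radius $|H|$ is at most a constant times its value at the center. (The two signs are exchanged by duality.) Second, if $\delta H$ is bounded in the disc, then $F^+$ is bounded and Lipschitz in the smaller disc, uniformly in $\delta$. Subsequential limits of such $F^+$ are holomorphic.

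By a \emph{pair} $F=(F^+,F^-)$ we mean holomorphic half-differentials $F^+$ and $\ov{F^-}$ which are sections of $L_\chi$ and $L_{-\bar\chi}$ respectively. Thus $F^+$ and $F^-$ have the same multipliers. We say that $X_\delta$ \emph{converges} to $F$ if \eqref{eq:shol} holds up to $o(1)$, with $F^\pm$ evaluated at $c$, locally uniformly away from $\cP$ and the $u_i$. A pair is \emph{admissible} in an open set if it has no singularity there other than the $u_i$, in particular none at $\cP$, and if near each $u_i$, for some $c_i\in\C$,
\begin{equation}\label{eq:tie}
F^+=c_i(z-u_i)^{-1/2}+O(|z-u_i|^{1/2}),\qquad F^-=-c_i\,\ov{(z-u_i)^{-1/2}}+O(|z-u_i|^{1/2}).
\end{equation}

\begin{lem}\label{lem:compact}
Let $D$ be a coordinate disc centered at $p\in\Sigma$ such that $D\setminus\{p\}$ avoids $\cP$ and the $u_i$. Let $X_\delta$ be solutions in $D$, uniformly bounded on an annulus around $p$. Then, inside the outer boundary of the annulus, a subsequence converges to an admissible pair.
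\end{lem}

\begin{proof}
The twist is trivial over $D$, so we may assume that $X_\delta$ is real. Normalize $H$ to vanish at a point of the annulus. Then $\delta H$ is bounded on compact subsets of the annulus, and by Lemma \ref{lem:H} it is bounded above inside. Apply the first result of \cite{CS12} to $\mathrm{const}-\delta H$ along chains of discs. This shows that $\delta H$ is locally bounded away from $\cP$ and the $u_i$. The second result gives a subsequential limit $(F^+,\ov{F^+})$.

By \eqref{eq:dH}, the harmonic function $-2\re\int(F^+)^2dz$ is single-valued and bounded above in the punctured disc. In a holomorphic coordinate $w$ centered at $p$, it thus equals $a\log|w|$ plus a function harmonic at $p$, with $a\ge0$. So $(F^+)^2dz$ has at most a simple pole at $p$, with residue $-a/2$. If $p=u_i$, this gives \eqref{eq:tie} with $c_i$ imaginary. Otherwise $F^+$ is a single-valued multiple of $(dw)^{1/2}$. Its square then has even order, and so has no pole.
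\end{proof}

We now describe two kernels on a rhombic tiling of the whole plane. All constants depend only on $\alpha_0$.

\begin{lem}\label{lem:plane}
There is a real antisymmetric kernel $\KC$ with $K\KC=\mathrm{Id}$, whose block on an edge $e$ is $\kappa_eJ^{-1}$, and such that the corner function of $\KC\rho_e^+$ is
\begin{equation}\label{eq:plane}
\frac{2\lambda_e\delta}{\pi}\,e^{\ii\phi_c/2}\Big(\frac1{c-e}+O\Big(\frac{\delta}{|c-e|^2}\Big)\Big).
\end{equation}
\end{lem}

\begin{proof}
Kenyon's discrete Cauchy kernel \cite[Section 4]{Ken}, see also \cite[Theorem 2.21]{CS11}, is, in a suitable normalization, a function $\Gamma$ on the vertices of the tiling with the following properties. On each rhombus other than that of $e$, its difference quotients along the two diagonals agree. For a corner $c=(vf)$, we have $\Gamma(v)+\Gamma(f)=(c-e)^{-1}+O(\delta|c-e|^{-2})$. At a vertex $w$ of the rhombus of $e$ with angle $2\varphi$, we have $\Gamma(w)=\varphi\cot\varphi/(w-e)$.

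Put $X(c)=\delta e^{\ii\phi_c/2}(\Gamma(v)+\Gamma(f))$. On the rhombus of an edge $e'\ne e$ with a half-edge $h$, the sum $\Gamma(v)+\Gamma(f)$ is an affine function of $v+f-2e'=-\delta e^{2\ii\phi_h}e^{-\ii\phi_c}$. So \eqref{eq:shol} holds there.

For $e$ itself, rotate so that $\phi_h=0$. Write $\alpha=\alpha_e$, $p=\alpha/\sin\alpha$ and $q=(\frac\pi2-\alpha)/\cos\alpha$. Then $X(h^\pm)=-e^{\pm\ii\alpha/2}(p\pm\ii q)$ and $X(h^{*\pm})=-\ii X(h^\pm)$. Hence, on $e$,
\[
\psi=\big(p\sin\tfrac\alpha2+q\cos\tfrac\alpha2\big)J^{-1}\rho_e^+,\qquad A\psi=\big(q\sin\tfrac\alpha2-p\cos\tfrac\alpha2\big)\rho_e^+,\qquad K\psi=\frac{\pi}{2\lambda_e}\rho_e^+.
\]
Set $\KC\rho_e^+=2\lambda_e\psi/\pi$, and define $\KC\rho_e^-$ by conjugation. The block on $e$ is as claimed, because
\[
2y_e\cdot\frac{2\lambda_e}{\pi}\big(p\sin\tfrac\alpha2+q\cos\tfrac\alpha2\big)=\frac2\pi\big(p\sin\alpha+q\cos\alpha+q\big)=1+\bar\en_e.
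\]
Antisymmetry follows from that of $K$ by summation by parts in a disc of radius $r\to\infty$, the boundary terms being $O(r^{-1})$.
\end{proof}

The second kernel was constructed in \cite{Dub} and \cite[Sections 3 and 5]{CIM}. For every vertex or face $o$, there is a real solution $Y_o$ on all rhombi which \emph{branches} at $o$, that is, has an additional monodromy $-1$ around $o$. It equals $\pm1$ on the corners incident to $o$. Uniformly for $c-o$ in compact subsets of $\C\setminus\{0\}$,
\begin{equation}\label{eq:Y}
Y_o(c)=(2\delta/\pi)^{1/2}\re\big[\varsigma\, e^{\ii\phi_c/2}(c-o)^{-1/2}\big]+o(\delta^{3/2}),
\end{equation}
where, in our phase convention, $\varsigma=1$ for a vertex and $\varsigma=\ii$ for a face. The accuracy depends on $c$ being the midpoint of the corner. This kernel is used only in Section \ref{sec:spin}.

\section{Scaling limits of the fermionic observables}\label{sec:limits}

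We first solve the continuous problem, by formulae suggested by bosonization. For real spin structures, related formulae were derived in \cite{BI} by pinching handles.

Consider points $p_j$ carrying a \emph{charge} $q_j=\pm1$ and a \emph{type} $+$ or $-$. For a list $\mathbf p$ of distinct points of one type and any $s\in\{\pm1\}^n$, put
\[
V_{\chi,s}(\mathbf p)=\theta_\chi\Big(\sum_jq_jp_j+d_s\Big)\prod_j\Pi_s(p_j)^{q_j}\prod_{j<l}E(p_j,p_l)^{q_jq_l}
\]
if $\sum q_j+\frac12\sum s_i=0$, and $V_{\chi,s}(\mathbf p)=0$ otherwise. The roots $E(p_j,u_i)^{1/2}$ are chosen independently of $s$.

When $z$ goes around $\mathcal A_j$ or $\mathcal B_j$, the prime form $E(z,w)$ is multiplied, up to a sign independent of $w$, by $1$ or $\exp(-\pi\ii\tau_{jj}-2\pi\ii(z-w)_j)$ respectively. These factors cancel against those of $\theta$. Thus, as a function of a point of charge $+1$, $V_{\chi,s}$ is a half-differential ramified at the $u_i$. Its multipliers are $e^{2\pi\ii a_j}$ and $e^{-2\pi\ii b_j}$, times signs independent of $\chi$, $s$ and the other points. These signs define $L_0$, and $V_{\chi,s}$ is a section of $L_\chi$. For $n=0$, this is the usual labeling of spin structures by characteristics.

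For a list of total charge zero, with sublists $\mathbf p^\pm$ of the two types, put
\[
\cV_\chi(\mathbf p)=\sum_{s\in\{\pm1\}^n}N_s\,V_{\chi,s}(\mathbf p^+)\,\ov{V_{-\bar\chi,-s}(\mathbf p^-)}.
\]
As $\theta_{-\chi}(-d)=\theta_\chi(d)$, we have $\cV_\chi(\emptyset)=\Theta_\chi=\Theta_{-\chi}$. If $\Theta_\chi\ne0$, let
\[
S^{tt'}(z,w)=\cV_\chi(z,w)/\Theta_\chi,
\]
where $z$ has charge $+1$ and type $t$, and $w$ has charge $-1$ and type $t'$. For $z,w$ in one chart, define $S_\reg$ by subtracting $(z-w)^{-1}$ from $S^{++}$ and its conjugate from $S^{--}$. Let $\mathbf S$ be the $2k\times2k$ matrix with off-diagonal blocks $S(z_j,z_l)$ and diagonal blocks $S_\reg(z_j,z_j)$.

\begin{prop}\label{prop:cont}
\textup{(i)} Let the first point $z$ of a list have charge $+1$. The values of $\cV_\chi$ for the two types of $z$ form a pair which is admissible on $\Sigma$, except for simple poles at the points of charge $-1$, each in the component of its own type.

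\textup{(ii)} If $\Theta_\chi\ne0$, then the only pair admissible on all of $\Sigma$ is zero.

\textup{(iii)} If $\Theta_\chi\ne0$, then $\Theta_\chi\det\mathbf S=\pm\cW_\chi$, with a sign independent of $\chi$.
\end{prop}

\begin{proof}
(i) Only \eqref{eq:tie} needs checking. Let $\mathbf p$ be the rest of the list. Let $s$ and $s'$ differ only in $s_i=-1$, $s_i'=1$, and put $Q=\prod_{l\ne i}E(u_i,u_l)^{s_l/2}$, so that $N_{s'}=N_s|Q|^2$. As $z\to u_i$,
\begin{align*}
(z-u_i)^{1/2}\,V_{\chi,s}(z,\mathbf p^+)&\to(-1)^{|\mathbf p^+|}\,Q\,V_{\chi,s'}(\mathbf p^+),\\
(z-u_i)^{1/2}\,V_{-\bar\chi,-s'}(z,\mathbf p^-)&\to(-1)^{|\mathbf p^-|}\,Q^{-1}V_{-\bar\chi,-s}(\mathbf p^-).
\end{align*}
Since $|\mathbf p^+|+|\mathbf p^-|$ is odd, the term $s$ of the first component and the term $s'$ of the second have opposite singular coefficients. All singular terms arise in this way.

(ii) Let $F$ be admissible, and let $\tilde F=S^{\pm t}(\cdot,w)$ for the characteristic $-\chi$. The form $F^+\tilde F^+dz+F^-\tilde F^-d\bar z$ is closed and single-valued. By \eqref{eq:tie}, its integral around each $u_i$ vanishes. So its integral around $w$ vanishes too, that is, $F^t(w)=0$.

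(iii) Let $p_1,\dots,p_m$ have charge $+1$ and $w_1,\dots,w_m$ charge $-1$, with arbitrary types. We claim that
\begin{equation}\label{eq:Fay}
\cV_\chi(p_1,\dots,p_m,w_1,\dots,w_m)=\pm\Theta_\chi\det[S(p_j,w_l)],
\end{equation}
the superscripts of $S$ being the types of its arguments. For $n=0$, this is Fay's identity \cite{Fay}. In general, view both sides as pairs in $p_1$. By (i) and (ii), each is a linear combination of the $S(\cdot,w_l)$, with its residues as coefficients. By induction on $m$, the coefficients on both sides are $\pm\Theta_\chi$ times the cofactors of the first row. If all these cofactors vanish, we are done. Otherwise the last $m-1$ rows have a one-dimensional kernel. Both coefficient vectors lie in it, since both sides vanish when $p_1=p_j$ with equal types, $j\ge2$. So they agree up to a common sign, which proves \eqref{eq:Fay}.

Now take $m=2k$. For each type, place a charge $-1$ at each $z_j$ and a charge $+1$ at $z_j+t_j$, with independent increments for the two types. By analyticity, the sign in \eqref{eq:Fay} does not depend on $\chi$ or on the increments. Take the constant term of the Laurent expansion in the increments (conjugated for type $-$). On the right, this is done row by row and gives $\Theta_\chi\det\mathbf S$. On the left, we use $E(z+t,z)=t(1+O(t^2))$ and
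\[
\frac{E(z_j+t_j,z_l+t_l)E(z_j,z_l)}{E(z_j+t_j,z_l)E(z_j,z_l+t_l)}=1+t_jt_l\big(B(z_j,z_l)+O(|t_j|+|t_l|)\big).
\]
Up to a sign depending only on the ordering, the constant term of $V_{\chi,s}$ is therefore $W_{\chi,s}$. Finally, $W_{-\bar\chi,-s}=(-1)^kW_{\bar\chi,s}$.
\end{proof}

\begin{thm}\label{thm:conv}
Let $\chi_\delta\to\chi$ with $\Theta_\chi\ne0$. Then $K=K_{\chi_\delta}$ is invertible for small $\delta$. Moreover, let $D$ be a small disc centered at $p\in\Sigma\setminus\cP$. Let $\psi_\delta^0$ be functions in $D$ which converge in $D\setminus\{p\}$ to a pair $F_0$, and suppose that $\rho_\delta=K\psi_\delta^0$ is supported on one edge tending to $p$. Then $\psi_\delta=K^{-1}\rho_\delta$ converges in $\Sigma\setminus\{p\}$ to the unique pair $F$ which is admissible there and such that $F-F_0$ is admissible in $D$. Also, $\psi_\delta-\psi_\delta^0$ converges to $F-F_0$ in $D$.
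\end{thm}

\begin{proof}
Remove small fixed discs around $p$, the $u_i$ and the points of $\cP$. For a function $\psi_\delta$, let $M_\delta$ be the maximum of $|X_\delta|$ on the rest of $\Sigma$, in a fixed finite set of trivializations.

Suppose that $K\psi_\delta=0$ and $\psi_\delta\ne0$ along a sequence. Then $M_\delta>0$ by the last claim of Lemma \ref{lem:H}. By Lemma \ref{lem:compact}, a subsequence of $\psi_\delta/M_\delta$ converges to a pair admissible on $\Sigma$. The convergence is uniform outside the removed discs, so the limit is non-zero. This contradicts Proposition \ref{prop:cont}(ii).

Now let $\psi_\delta=K^{-1}\rho_\delta$. If $M_\delta\to\infty$ along a sequence, we get the same contradiction, applying Lemma \ref{lem:compact} near $p$ to $(\psi_\delta-\psi_\delta^0)/M_\delta$. So $M_\delta$ is bounded. The same lemma gives subsequential limits with the stated properties, and they coincide by Proposition \ref{prop:cont}(ii).
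\end{proof}

Apply this with $\psi_\delta^0=\frac{\pi}{2\lambda_e\delta}\KC\rho_e^{t'}$ and $p$ distinct from the $u_i$. By \eqref{eq:plane}, the limit is $S^{\pm t'}(\cdot,p)$. Put $b_e^\pm=(\pi/\delta)^{1/2}\rho_e^\pm/(2\lambda_e)$. Then \eqref{eq:psiF} gives
\begin{equation}\label{eq:entries}
\begin{aligned}
\langle b_{e'}^t,K_\chi^{-1}b_e^{t'}\rangle&=-\ii t\,S^{tt'}(e',e)+o(1)&&\text{for $e,e'$ apart},\\
\langle b_{e'}^t,(K_\chi^{-1}-\KC)b_e^{t'}\rangle&=-\ii t\,S_\reg^{tt'}(e',e)+o(1)&&\text{for $e,e'$ in one small disc}.
\end{aligned}
\end{equation}
Since the theorem allows arbitrary sequences, this is locally uniform in $\chi\in\{\Theta_\chi\ne0\}$ and in $e,e'$ away from $\cP$ and the $u_i$.

The functions $\theta_\nu$ have no common zero, by Lefschetz's theorem \cite[Chapter II, \S1]{Mum}. So we can fix $\nu_0$ with $\Theta_{\nu_0}>0$ and put
\[
C_\delta=\det K_{\nu_0}/\Theta_{\nu_0},
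\]
which is positive for small $\delta$.

\begin{prop}\label{prop:det}
We have $\det K_\chi/C_\delta\to\Theta_\chi$ locally uniformly on $\{\chi:\Theta_\chi\ne0\}$.
\end{prop}

\begin{proof}
This set is connected, so it suffices to prove convergence of the logarithmic derivatives. Let $\gamma$ be a smooth loop avoiding $\cP$ and the $u_i$, and approximate it by a dual path with $O(\delta^{-1})$ steps. Let $N(h)=1$ if the path crosses the edge of $h$ from right to left, $N(h)=-1$ for the opposite crossing, and $N(h)=0$ otherwise. Replacing $J$ by $e^{tN}J$ adds $t/(2\pi\ii)$ to $b_j$ if $\gamma=\mathcal A_j$, and to $a_j$ if $\gamma=\mathcal B_j$. The derivative of $\log\det K_\chi$ in $t$ is $\tr(yNJK_\chi^{-1})$.

Consider a crossed edge $e$, with $N(h)=1$. The block $\kappa_eJ^{-1}$ of $\KC$ contributes nothing to the trace. By \eqref{eq:entries}, on $e$,
\[
(K_\chi^{-1}-\KC)\rho_e^{\pm}=-\frac{2\ii\lambda_e^2\delta}{\pi}\big(S_\reg^{+\pm}\rho_e^--S_\reg^{-\pm}\rho_e^+\big)+o(\delta).
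\]
Also $N\rho_e^\mp=e^{\pm\ii\phi_h}\rho_e^\pm$. So $e$ contributes $\pi^{-1}\delta\sin\alpha_e\,(S_\reg^{++}e^{\ii\phi_h}+S_\reg^{--}e^{-\ii\phi_h})+o(\delta)$. The step of the dual path is $2\ii\delta\sin\alpha_e\,e^{\ii\phi_h}$. Hence $\partial_{b_j}\log\det K_\chi$ and $\partial_{a_j}\log\det K_\chi$ converge to the periods, along $\mathcal A_j$ and $\mathcal B_j$ respectively, of the form
\[
S_\reg^{++}(z,z)dz-S_\reg^{--}(z,z)d\bar z=\frac1{\Theta_\chi}\sum_{\sum s_i=0}N_s\Big(\ov{\theta_{\bar\chi}(d_s)}\,W_{\chi,s}(z)dz+\theta_\chi(d_s)\,\ov{W_{\bar\chi,s}(z)dz}\Big).
\]

The periods of $d\log\Pi_s$ along $\mathcal A_j$ and $\mathcal B_j$ are $\pi\ii m$ and $\pi\ii m'+2\pi\ii(d_s)_j$, with integers $m,m'$ independent of $\chi$. From the theta series, $\partial_{b_j}\theta_\chi=\nabla_j\theta_\chi$ and $\partial_{a_j}\theta_\chi(d)=(\tau\nabla+2\pi\ii(d+b))_j\theta_\chi(d)$. Thus
\[
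\oint_{\mathcal A_j}W_{\chi,s}\,dz=(\partial_{b_j}+\pi\ii m)\theta_\chi(d_s),\qquad\oint_{\mathcal B_j}W_{\chi,s}\,dz=(\partial_{a_j}+\pi\ii m'-2\pi\ii b_j)\theta_\chi(d_s).
\]
The terms without derivatives cancel against those of the conjugate summand. The periods are therefore $\partial_{b_j}\log\Theta_\chi$ and $\partial_{a_j}\log\Theta_\chi$.
\end{proof}

\section{Proofs of Theorem \ref{thm:energy} and Theorem \ref{thm:sectors}}

The next proposition treats every sector, whether or not $\Theta_\nu$ vanishes.

\begin{prop}\label{prop:sector}
For all even $n\ge0$, all $k\ge0$ and every $\nu$,
\[
\frac{Z_{L_\nu}[e_1,\dots,e_k]}{C_\delta^{1/2}\prod_ex_e}\longrightarrow\cW_\nu^{1/2}.
\]
\end{prop}

\begin{proof}
\emph{The square.} Fix a small $r>0$. Let $\mu_j$ be any probability measure on the edges within distance $r$ of $z_j$, and put
\[
b_j^\pm=\sum_e\mu_j(e)b_e^\pm,\qquad\beta_j=\sqrt2\re b_j^+,\qquad\text{so that }J\beta_j=\sqrt2\im b_j^+.
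\]
As $\KC$ is antisymmetric, we can define $\eta_j$ by $U_j^\top\KC U_j=\eta_jI^{-1}$. When $\mu_j$ is the point mass at $e_j$, we have $|\beta_j|^2=\pi/(2\delta\lambda_{e_j}^2)=2\pi y_{e_j}/\ell_{e_j}$ and $\eta_j=\kappa_{e_j}|\beta_j|^2$. By Lemma \ref{lem:Q}(ii), we must show that $\cQ/C_\delta^{1/2}\to\cW_\nu^{1/2}$ in that case.

Trivialize the twist over the $k$ discs. The function
\[
\mathcal D_\delta(\chi)=C_\delta^{-1}\det\begin{pmatrix}K_\chi&U\\U^\top&R\end{pmatrix}
\]
is entire, and $\mathcal D_\delta(\nu)=\cQ^2/C_\delta$. Since $\Theta\not\equiv0$, some complex line through $\nu$ contains a circle centered at $\nu$ on which $\Theta$ does not vanish. On that circle,
\[
\mathcal D_\delta(\chi)=C_\delta^{-1}\det K_\chi\cdot\det(U^\top K_\chi^{-1}U-R)=(-1)^k\Theta_\chi\det\mathbf S+O(r)+o(1).
\]
Here we used Proposition \ref{prop:det} and averaged \eqref{eq:entries} over the $\mu_j$. The sign comes from the change of basis from $(b_j^+,b_j^-)$ to $U_j$, which has determinant $\ii$. By Proposition \ref{prop:cont}(iii), the main term is the entire function $\pm\cW_\chi$. The maximum principle extends the estimate to the center of the circle. As $\cQ^2$ and $\cW_\nu$ are both non-negative, we get
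\begin{equation}\label{eq:square}
\big|\cQ^2/C_\delta-\cW_\nu\big|\le O(r)+o(1),
\end{equation}
uniformly in the $\mu_j$. The same holds if the $\eta_j$ are changed by $o(1)$. For point masses $r$ is arbitrary, so $\cQ^2/C_\delta\to\cW_\nu$. If $\cW_\nu=0$, the proof is complete.

\emph{The sign.} Let $\cW_\nu>0$, and fix $r$ so small that the $O(r)$ term in \eqref{eq:square} is below $\cW_\nu/2$. We make three continuous deformations, along which \eqref{eq:square} keeps $\cQ$ non-zero for small $\delta$.

First, deform each $\mu_j$ linearly from the point mass to the uniform measure on the edges of its disc.

Second, deform each $\eta_j$ to $0$. To see that this is a change by $o(1)$, note that the main term of \eqref{eq:plane} gives a multiple of $\rho_{e'}^-$ on an edge $e'$, and $\langle\rho_{e'}^-,\rho_{e'}^-\rangle=0$. Hence $\langle\rho_{e'}^-,\KC\rho_e^+\rangle=O(\delta^2/(\delta^2+|e-e'|^2))$. For the uniform measure, this yields
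\[
|\eta_j|=|\langle b_j^-,\KC b_j^+\rangle|=O\big(\delta r^{-2}\log(1/\delta)\big).
\]

Third, take all edges incident to a vertex violating \eqref{eq:angle}, and multiply their weights by a common factor, decreasing from $1$ until \eqref{eq:angle} holds everywhere. At isoradial vertices \eqref{eq:angle} is an equality, so these edges lie in shrinking neighborhoods of $\cP$. Any choice of the factor for each $\delta$ therefore gives an isoradial approximation of $\Sigma$. Consequently, \eqref{eq:square} holds uniformly along this deformation, with $C_\delta>0$ computed from the current weights.

At the end, $\cQ\ge0$ by Lemma \ref{lem:Q}(iii). So $\cQ$ was positive at the start.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:energy} and \ref{thm:sectors}]
For $n=0$, we have $\cW_\nu=|W_\nu|^2$ and $\Theta_\nu=|\theta_\nu(0)|^2$. Proposition \ref{prop:sector} with $k=0$ gives Theorem \ref{thm:sectors}. Applying it to the numerator and the denominator of \eqref{eq:sectors} gives Theorem \ref{thm:energy}.
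\end{proof}

\section{Proof of Theorem \ref{thm:mixed}}\label{sec:spin}

It remains to compare different positions of the spins, and it suffices to do so in one non-degenerate sector. We adapt the contour integral argument of \cite{CIM}. Write $Z_\nu(u^\delta)$ for $Z_{L_\nu}$, with $L_\nu$ transported continuously when the spins move.

\begin{lem}\label{lem:move}
Suppose that $n>0$ and $\Theta_\nu\ne0$. Let $\tilde u^\delta$ be obtained from $u^\delta$ by moving $f=u_1^\delta$ to an adjacent face $f'$. Then
\[
\big|Z_\nu(\tilde u^\delta)/Z_\nu(u^\delta)\big|=1+\re\big[(f'-f)\,\partial_{u_1}\log\Theta_\nu\big]+o(\delta).
\]
\end{lem}

\begin{proof}
Let $e$ separate $f$ from $f'$. Let $h$ be the half of $e$ that has $f$ on its left, let $v$ be its vertex, and put $c=h^+$, $c'=h^-$, $y=y_e$. The matrix $K=K_\nu$ is invertible and antisymmetric, so the block of $K^{-1}$ on $e$ is $\kappa J^{-1}$ for some real $\kappa$. Moving the spin changes the sign of $J$ on $e$. The modulus of the ratio of Pfaffians is thus $|1-2y\kappa|$.

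Giving the corner $c$ opposite values in its two rhombi turns a branching at $v$ into a branching at $f$. In this way $\delta^{-1/2}Y_v$ defines a function $X^0$ for $L_\nu$ near $u_1$. It is a solution on all edges but $e$, and becomes one on $e$ after changing the sign of $X^0(c)$. By \eqref{eq:X}, the last property means that
\[
(K\psi^0)(h)=-X^0(c),\qquad(K\psi^0)(h^*)=yX^0(c).
\]
Let $\psi$ be the result of applying $K^{-1}$ to this source. From $\langle\psi,K\psi\rangle=0$ we get $\psi(h)=y\psi(h^*)$, and from the block of $K^{-1}$ we get $\psi(h^*)=-\kappa X^0(c)$. Hence
\[
X(c)=y\psi(h^*)-(K\psi)(h)-\psi(h)=X^0(c),\qquad X(c')=X(c)+2\psi(h)=(1-2y\kappa)X(c).
\]
The first equality shows that $X$, too, can be viewed as a solution branching at $v$ instead of $f$. The second shows that the required ratio is $|X(c')/X(c)|$.

We next identify the limit of $X$. Multiply the pair $\cV_\nu(\cdot,w)$, with $w$ of type $+$, by $E(w,u_1)^{1/2}$ and let $w\to u_1$. Only terms with $s_1=1$ survive, and the limit $\Phi$ is admissible away from $u_1$. With $Q_s(z)=\prod_{i\ne1}E(z,u_i)^{s_i/2}$,
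\[
\Phi^+(z)=E(z,u_1)^{-1/2}\sum_{s_1=1,\ \sum s_i=0}N_s\,\theta_\nu(z-u_1+d_s)\,\ov{\theta_\nu(d_s)}\,\frac{Q_s(z)}{Q_s(u_1)}.
\]
In the other component, flip $s_1$ as in the proof of Proposition \ref{prop:cont}(i), and then replace $s$ by $-s$. As $\theta_\nu$ is even or odd, this gives $\Phi^-=\ov{\Phi^+}$. By the same symmetry, the terms with $s_1=1$ make up half of $\Theta_\nu$. The $z$-derivative of each summand at $u_1$ is $2\partial_{u_1}(N_s|\theta_\nu(d_s)|^2)$. Therefore
\begin{equation}\label{eq:Phi}
\Phi^+(z)=\tfrac12\Theta_\nu\,(z-u_1)^{-1/2}\Big(1+2(z-u_1)\,\partial_{u_1}\log\Theta_\nu+O((z-u_1)^2)\Big).
\end{equation}
By \eqref{eq:Y} and Theorem \ref{thm:conv} with $p=u_1$, the function $X$ converges to a non-zero real multiple of $\Phi$.

Polarizing Lemma \ref{lem:H} shows that the product of two real solutions, with corners oriented from faces to vertices, is a closed form. Let $I_f$ be the integral of $XY_f$ along a contour of corners approximating a small fixed circle around $u_1$. This form fails to be closed only on the rhombus of $e$, through the sign at $c$. Hence $I_f=\pm2X(c)$. Cutting along $c'$ instead gives $I_{f'}=\pm2X(c')$.

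Choose the sign of $Y_{f'}$ so that it is close to $Y_f$ on the contour. By \eqref{eq:Y}, the difference $Y_{f'}-Y_f$ is given, up to $o(\delta^{3/2})$, by the same expression with $\frac12(f'-f)(c-u_1)^{-3/2}$ in place of $(c-o)^{-1/2}$. The polarized form of \eqref{eq:dH} now gives
\[
\frac{I_{f'}-I_f}{I_f}=\frac{\re\oint\frac\ii2(f'-f)(z-u_1)^{-3/2}\,\Phi^+dz}{\re\oint\ii(z-u_1)^{-1/2}\,\Phi^+dz}+o(\delta).
\]
By \eqref{eq:Phi}, the quotient on the right is $\re[(f'-f)\partial_{u_1}\log\Theta_\nu]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mixed}]
Write $\sigma_u=\prod_i\sigma_{u_i^\delta}$. By \eqref{eq:sectors} and Proposition \ref{prop:sector},
\[
\frac{\E[\sigma_u\prod_j\pi\en_{e_j}/\ell_{e_j}]}{\E[\sigma_u]}\to\frac{\sum_\nu\cW_\nu^{1/2}}{\sum_\nu\Theta_\nu^{1/2}},\qquad\frac{Z_\nu(u^\delta)}{\sum_{\nu'}Z_{\nu'}(u^\delta)}\to\frac{\Theta_\nu^{1/2}}{\sum_{\nu'}\Theta_{\nu'}^{1/2}}.
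\]
By the first limit, it remains to prove that
\[
T_\delta(u):=\frac{\E[\sigma_u]}{C_\sigma^n\delta^{n/8}\mathcal F(u)}\to1,\qquad\text{where}\quad\mathcal F(u)=2^{-n/4}\frac{\sum_\nu\Theta_\nu(u)^{1/2}}{\sum_\nu|\theta_\nu(0)|}.
\]

Every configuration $u$ has a neighborhood in which some $\Theta_\nu$ does not vanish. Lemma \ref{lem:move} is locally uniform there, since it holds along arbitrary sequences, and it applies to each spin. Summing it along dual paths with $O(\delta^{-1})$ steps, we get $|Z_\nu(\tilde u^\delta)/Z_\nu(u^\delta)|\to(\Theta_\nu(\tilde u)/\Theta_\nu(u))^{1/2}$ for $\tilde u$ near $u$. With the second limit above, this gives $T_\delta(\tilde u)/T_\delta(u)\to1$. The configuration space of $\Sigma\setminus\cP$ is connected, so the same holds for any two configurations.

Fix $n/2$ disjoint discs $D_l$ in isoradial charts. Let $\tilde u$ consist of one pair of points at distance $r$ at the center of each disc. As $r\to0$, the leading terms of $\Theta_\nu(\tilde u)$ are the $2^{n/2}$ terms with opposite signs in each pair. Each equals $r^{-n/4}(|\theta_\nu(0)|^2+o(1))$. Thus $\mathcal F(\tilde u)\sim r^{-n/8}$.

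By Griffiths' inequalities, $\E[\sigma_{\tilde u}]$ lies between the products of the two-point functions in the $D_l$ with free and with plus boundary conditions. So does the product of the two-point functions of the corresponding full-plane tilings. In the FK representation, conditioning on the outermost open circuit around the pair gives
\[
\E^{\mathrm{free}}_{D_l}[\sigma\sigma]\ge\mathbb P^{\mathrm{free}}_{D_l}[\text{an open circuit surrounds the pair}]\cdot\E^+_{D_l}[\sigma\sigma].
\]
An annulus of a suitable fixed modulus contains an open circuit with probability bounded below, for small $\delta$ and any boundary conditions \cite[Corollary 1.4]{Che}. So the last probability tends to $1$ as $\delta\to0$ and then $r\to0$. Finally, by \cite[Theorem 1.1]{CIM}, the full-plane two-point function is $(1+o(1))C_\sigma^2\delta^{1/4}r^{-1/4}$, uniformly over tilings with bounded angles. Hence $\limsup_{\delta\to0}|T_\delta(\tilde u)-1|\to0$ as $r\to0$, and so $T_\delta(u)\to1$.
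\end{proof}

\end{document}
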